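\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand\EE{\mathbb E}
\newcommand\RR{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cJ{\mathcal J}
\newcommand\Lip{\operatorname{Lip}}

\begin{document}

\title[Marginal Stability above Jamming]{Marginal Stability and the
Square-Root Law above Jamming in the Spherical Perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spherical perceptron with negative margin and quadratic penalty is a
standard mean-field model of soft particles compressed beyond jamming.
Franz, Parisi, Urbani and Zamponi predicted that its ground states are
marginally stable, in the sense that the spectrum of the Hessian reaches
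zero. We prove this for every negative margin and all densities in an
interval above the jamming threshold. On that interval we obtain the exact
density of vibrational modes, with its plateau and its non-Debye quadratic
law at low frequencies. We show that the excess number of contacts is
asymptotic to an explicit multiple of the square root of the pressure, and
that the pressure is of the order of the excess density. We also prove that
the prediction does not extend to the whole jammed phase: for very negative
margins and large densities, the limiting spectrum has a gap.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Packings of soft particles obey simple scaling laws just above the jamming
transition. For harmonic interactions, simulations
\cite{OSLN,SLN} show that the pressure grows linearly with the excess
density, that the number of contacts exceeds the number of degrees of
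freedom by an amount proportional to the square root of the pressure, and
that the density of vibrational modes is flat down to a frequency of the
same square-root order. Wyart, Silbert, Nagel and Witten \cite{WSNW} argued
that stability requires at least this many contacts, and explained the
observations by assuming that the bound is saturated. This assumption is
called \emph{marginal stability}. It also leads to a density of modes
proportional to $\omega^2$ at low frequencies $\omega$, whatever the
dimension \cite{DLDLW}.

Franz and Parisi \cite{FP} identified the spherical perceptron with
negative margin as the simplest model of these phenomena. Franz, Parisi,
Urbani and Zamponi \cite{FPUZ} computed its vibrational spectrum with the
replica method. They found a shifted Marchenko--Pastur law, and predicted
that its lower edge is exactly zero throughout the jammed glass phase. See
also \cite{FPSUZ}.

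Rigorous results are recent. The free energy at positive temperature was
determined in \cite{OA1}, and this formula is the only model-specific
result on which we rely. For margin $-1$, the paper \cite{OA2} establishes
a sharp threshold, the limiting gap and force laws at the threshold with
their exponents, and isostaticity: the number of contacts per degree of
freedom tends to one as the density decreases to the threshold. The
preprint \cite{AL}, which we know only from its citation in \cite{CM}, also
treats the free energy and isostatic jamming. To our knowledge, neither the
square-root law nor the absence of a spectral gap at a density strictly
above the threshold has been proved.

We prove both, for every negative margin. Marginal stability holds as an
exact identity on an interval of densities, and the scaling laws above hold
there (Theorems \ref{th:marginal} and \ref{th:scaling}). We also show that
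some restriction on the parameters is necessary, because the spectrum has a
gap in part of the jammed phase (Theorem \ref{th:gap}).

The proof uses a forward-backward stochastic differential equation attached
to a viscous Burgers equation. A spectral gap forces the order parameter to
be constant on a final time interval. On such an interval the equation can
be solved explicitly, and optimality gives three relations between its two
ends. We show that these relations are incompatible when the excess number
of contacts is small. The solution at earlier times is unknown, but only
one of its properties is needed: its distribution function is log-concave.

Our statements concern global minimizers and limiting spectral
distributions. We do not study individual extreme eigenvalues, and we do
not locate the boundary between the marginal and the gapped regions.

\vskip 2pt
Here is the model. Fix a density $\alpha>0$ and a margin $-\sigma<0$. Let
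$M=\lfloor\alpha N\rfloor$, and let $g_1,\dots,g_M$ be independent standard
Gaussian vectors in $\RR^N$. With $h_\pm=\max(\pm h,0)$, set
\[
h_\mu(x)=\sigma+\langle g_\mu,x\rangle,\qquad \phi(h)=\tfrac12h_-^2,\qquad
H_N(x)=\frac1N\sum_{\mu=1}^M\phi(h_\mu(x)).
\]
Let $x_N$ be any measurable choice of a minimizer of $H_N$ on the unit
sphere. Its \emph{contacts} are the elements of
$K_N=\{\mu:h_\mu(x_N)<0\}$. The energy, the pressure and the number of
contacts per degree of freedom are
\[
e_N=H_N(x_N),\qquad p_N=\frac1N\sum_\mu h_\mu(x_N)_-,\qquad
z_N=\frac{|K_N|}N.
\]
Since $\langle x_N,\nabla H_N(x_N)\rangle=\sigma p_N+2e_N$, the Hessian on
the sphere is the restriction to $x_N^\perp$ of the quadratic form
\begin{equation}\label{eq:hess}
\frac1N\sum_{\mu\in K_N}g_\mu g_\mu^\top-(\sigma p_N+2e_N)\,{\rm Id}.
\end{equation}
(If some $h_\mu(x_N)$ vanishes, we take this as the definition.) The
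vibrational frequencies are the square roots of its eigenvalues. In terms
of the limits $e,p,z$ as $N\to\infty$, marginal stability is the identity
\begin{equation}\label{eq:marginal}
\sqrt z=1+\sqrt{\sigma p+2e}.
\end{equation}

\vskip 2pt
Section \ref{se:general} identifies these limits and the limiting spectrum
at all densities above the threshold. Section \ref{se:marginal} contains the
proof of \eqref{eq:marginal} and of the scaling laws, and Section
\ref{se:gap} exhibits the gapped region. The passage from positive to zero
temperature is carried out in the appendix.

\section{\textbf{A General Limit Theorem for Ground States}}
\label{se:general}

Let $(W_t)_{0\le t\le1}$ be a Brownian motion with its augmented filtration
$(\mathcal F_t)$. We write $a_0=\PP\{\sigma+W_1<0\}$ and
$a_j=\EE[(\sigma+W_1)_-^j]$ for $j\ge1$. Let $\cL$ be the convex cone of
continuous, concave, non-increasing functions
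$\lambda:[0,1]\to[0,\infty)$. To $\lambda\in\cL$ we attach
\[
y=-\lambda',\qquad \chi=\lambda(1),\qquad \Lambda=1+\lambda,\qquad
\ell(dt)=y(t)\,dt+\chi\,\delta_1(dt).
\]
We use right derivatives, so that $y$ is non-negative, non-decreasing and
right-continuous on $[0,1)$. Note that $\ell([t,1])=\lambda(t)$. A
\emph{control} is a progressively measurable process $u$ with
$\EE\int u^2d\ell<\infty$. For $\psi$ continuous and bounded below, put
\[
G^u=\sigma+W_1+\int u\,d\ell,\qquad
V_\psi(\lambda)=\inf_u\EE\Bigl[\psi(G^u)+\frac12\int u^2\,d\ell\Bigr].
\]
Finally, let $V=V_\phi$ and
\[
\cP(\lambda)=\alpha V(\lambda)-\frac12\int_0^1\frac{dt}{\lambda(t)},\qquad
e=e(\alpha)=\sup_{\lambda\in\cL}\cP(\lambda).
\]

\begin{theorem}\label{th:general}
For all $\alpha,\sigma>0$, $e_N\to e$ in probability. There is
$\alpha_c=\alpha_c(\sigma)\in[1,\infty)$ such that $e>0$ if and only if
$\alpha>\alpha_c$.

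Let $\alpha>\alpha_c$. Then $p_N$ and $z_N$ converge in probability to
constants $p>0$ and $z>1$. With
\[
\zeta=\sigma p+2e,\qquad \theta_\pm=(\sqrt z\pm1)^2-\zeta,
\]
the empirical spectral distribution of the Hessian converges weakly, in
probability, to
\begin{equation}\label{eq:MP}
\frac{\sqrt{(\theta-\theta_-)(\theta_+-\theta)}}{2\pi(\theta+\zeta)}\,
\mathbf 1_{[\theta_-,\theta_+]}(\theta)\,d\theta .
\end{equation}
Moreover, $\cP$ has a maximizer. Every maximizer has $\chi>0$, and
$w=1+1/\chi$ satisfies
\begin{equation}\label{eq:edge}
z\le w^2,\qquad \theta_-=(w-\sqrt z)^2/w.
\end{equation}
\end{theorem}

\begin{remark}
The inequality $\theta_-\ge0$ is the stability bound of \cite{WSNW,FPUZ}.
The identity \eqref{eq:marginal} is equivalent to $\theta_-=0$, and also to
$z=w^2$.

This section is preparatory, and its tools are known. The control
formulation goes back to \cite{BD,AC} and the martingale duality to
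\cite{Mou}. For $\sigma=1$, a zero-temperature martingale problem and the
identification of the law of the $h_\mu$ by perturbing the potential appear
in \cite{OA2}.
\end{remark}

\subsection{The Forward-Backward System}

The optimal control is the backward component of
\begin{equation}\label{eq:fbsde}
\begin{cases}
dX_t=y(t)Y_t\,dt+dW_t,& X_0=\sigma,\\
dY_t=-A_t\,dW_t,& Y_1=(X_1)_-/\Lambda(1).
\end{cases}
\end{equation}
We solve it by mollification, with a one-sided gradient bound that comes
from the Riccati equation for $A$. This is the method of Carmona and
Delarue \cite[Section 2]{CD} for forward-backward systems associated with
scalar conservation laws.

\begin{proposition}\label{pr:fbsde}
For $\lambda\in\cL$, the system \eqref{eq:fbsde} has a solution of the form
$Y_t=v(t,X_t)$, $A_t=-\partial_hv(t,X_t)$, where $v\ge0$ is continuous and
the following hold.
\begin{enumerate}
\item[(i)] $v(t,\cdot)$ is convex and $0\le-\partial_hv\le1/\Lambda$.
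\item[(ii)] For $t>0$, the law of $X_t$ has no atom, and
$h\mapsto\PP\{X_t\le h\}$ is log-concave.
\item[(iii)] $t\mapsto\EE[A_t^2]$ is continuous on $(0,1]$, and
$\EE[A_1]-\EE[A_t]=\int_t^1y(s)\EE[A_s^2]\,ds$ for $t>0$.
\item[(iv)] If $y$ is a positive constant on $[t,1)$, then
\[
v(t,h)=y^{-1}\partial_h\log\EE\bigl[e^{-y\phi(h+W_{1-t})/\Lambda(1)}\bigr].
\]
In that case the law of $X_1$ given $X_t=h$ is the Gaussian law
$\mathcal N(h,1-t)$ tilted by $e^{-y\phi/\Lambda(1)}$.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof.} \textit{First Step. Mollified system.}
Replace $\lambda$ by its piecewise affine interpolation $\lambda^n$ on a
grid of mesh at most $1/n$. Then $\lambda^n\to\lambda$ uniformly and
$y^n\to y$ in $L^1$. On each interval of the grid, the Cole--Hopf
transformation solves
\[
\partial_tv^n+\tfrac12\partial^2_{hh}v^n+y^nv^n\partial_hv^n=0,\qquad
v^n(1,h)=\EE[(h+W_1/n)_-]/\Lambda(1).
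\]
The solution is smooth in $h$, with bounded space derivatives of every
positive order. Let $X^n$ be the diffusion with drift $y^nv^n$. By It\^o's
formula, $v^n(t,X^n_t)$ is a martingale, and so is
$A^n_t-\int_0^ty^n(s)(A^n_s)^2ds$. The function
$F=-\Lambda^n\partial_hv^n$ satisfies
\[
\partial_tF+\tfrac12\partial^2_{hh}F+y^nv^n\partial_hF
+(y^n/\Lambda^n)F(1-F)=0.
\]
Thus each of $F$, $1-F$ and $-\partial_hF$ solves a homogeneous linear
equation with bounded potential and non-negative terminal value. All three
are non-negative, which is (i) for $v^n$.

The martingale property gives $v^n\ge0$. The drift is then non-negative, so
$v^n(t,h)\le\EE[v^n(1,h+W_{1-t})]\le|h|+2$. For $t<t'$ it also gives
\[
|v^n(t,h)-v^n(t',h)|\le\sqrt{t'-t}
+(|h|+2)\bigl(\lambda^n(t)-\lambda^n(t')\bigr).
\]
Along a subsequence, $v^n$ converges locally uniformly on $[0,1]\times\RR$
to a function $v$ satisfying (i). By Gronwall's lemma, $X^n$ converges
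uniformly, almost surely, to the solution of
\begin{equation}\label{eq:forward}
X_t=\sigma+W_t+\int_0^ty(s)v(s,X_s)\,ds.
\end{equation}

\textit{Second Step. Proof of (ii).}
Equation \eqref{eq:forward} can be solved for every continuous path $W$.
Since $v(s,\cdot)$ is convex, a convex combination of two solutions is a
supersolution of the equation driven by the same combination of the two
paths. By comparison, $X_t$ is a convex function of the path. The Wiener
measure is log-concave \cite{Bor}, so the distribution function of $X_t$ is
log-concave. Next write $W_s=B_s+sW_1$, where the bridge $B$ is independent
of $W_1$. Given $B$, the variable $X_t$ is strictly increasing in $W_1$,
and therefore has no atom.

\textit{Third Step. Passage to the limit.}
Fix $t>0$. By (ii), the convex function $v(t,\cdot)$ is almost surely
differentiable at $X_t$. Hence $A^n_t\to A_t$, and $A_{t'}\to A_t$ as
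$t'\to t$, almost surely. These variables lie in $[0,1]$, so
\eqref{eq:fbsde} and (iii) follow by dominated convergence. The formula in
(iv) is the limit of the Cole--Hopf formula for $v^n$. It shows that $X$ is
a Doob transform of Brownian motion on $[t,1]$, which gives the conditional
law. \qed

\subsection{Duality and Optimality Conditions}

For a non-negative $\xi\in L^2(\mathcal F_1)$, put
$\xi_t=\EE[\xi|\mathcal F_t]$ and
\[
\cJ_\lambda(\xi)=-\EE\Bigl[\xi(\sigma+W_1)+\frac12\xi^2
+\frac12\int\xi_t^2\,\ell(dt)\Bigr].
\]
For any control $u$,
\begin{equation}\label{eq:square}
\EE\Bigl[-\xi G^u-\frac12\xi^2+\frac12\int u^2d\ell\Bigr]
=\cJ_\lambda(\xi)+\frac12\EE\int(u_t-\xi_t)^2\,\ell(dt).
\end{equation}
We have $\phi(h)\ge-\xi h-\xi^2/2$, with equality when $\xi=h_-$. The
variable
\[
G:=G^Y=X_1+\chi Y_1=(X_1)_+-(X_1)_-/\Lambda(1)
\]
satisfies $G_-=Y_1$. Hence the control $Y$ is optimal, and
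\begin{equation}\label{eq:dual}
V(\lambda)=\max_{\xi\ge0}\cJ_\lambda(\xi)=\cJ_\lambda(Y_1)
=\frac12\EE[Y_1^2]+\frac12\int\EE[Y_t^2]\,\ell(dt).
\end{equation}

We record some consequences. Since
$\int\EE[\xi_t^2]\ell(dt)=\lambda(0)\xi_0^2+\int\lambda\,d\EE[\xi_t^2]$,
the functional $V$ is non-increasing in $\lambda$. Testing with $\xi=Y_1$
gives, for $\tilde\lambda\in\cL$,
\begin{equation}\label{eq:tangent}
\begin{split}
V(\tilde\lambda)-V(\lambda)&\ge-\frac12\int\EE[Y_t^2]\,(\tilde\ell-\ell)(dt)\\
&=-\frac12(\tilde\lambda-\lambda)(0)Y_0^2
-\frac12\int_0^1(\tilde\lambda-\lambda)(t)\,\EE[A_t^2]\,dt.
\end{split}
\end{equation}
As $Y_1\le(W_1)_-$ and $A\le1$, it follows that $V$ is Lipschitz for the
norm $|\lambda(0)|+\|\lambda\|_{L^1}$. The strong concavity of
$\cJ_\lambda$ gives
\begin{equation}\label{eq:stab}
\EE[(Y_1-\tilde Y_1)^2]\le\|\lambda-\tilde\lambda\|_\infty.
\end{equation}
For affine $\lambda(t)=\chi+y(1-t)$, optimizing over $u_1$ and then using
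the Bou\'e--Dupuis formula \cite{BD} gives
\begin{equation}\label{eq:affine}
V(\lambda)=-y^{-1}\log\EE\bigl[e^{-y\phi(\sigma+W_1)/(1+\chi)}\bigr],
\end{equation}
to be read as $a_2/(2+2\chi)$ when $y=0$. Every $\lambda\in\cL$ lies above
$\lambda(0)(1-t)$, so
\begin{equation}\label{eq:Vupper}
V(\lambda)\le-\frac1{\lambda(0)}
\log\EE\bigl[e^{-\lambda(0)\phi(\sigma+W_1)}\bigr]
\le\min\Bigl(\frac{a_2}2,\frac{\log2}{\lambda(0)}\Bigr).
\end{equation}

\begin{proposition}\label{pr:kkt}
Assume that $e>0$. Then $\cP$ has a maximizer, and every maximizer
$\lambda$ has $\chi>0$. Let $S\subset[0,1)$ be the support of the measure
$dy$, which includes an atom of mass $y(0)$ at $0$. Define
\[
p=\alpha Y_0,\quad z=\alpha\PP\{X_1<0\},\quad\zeta=\sigma p+2e,\quad
\Gamma(t)=\alpha\EE[Y_t^2]-\int_0^t\frac{ds}{\lambda(s)^2}.
\]
Then $0\notin S$ and $\int_t^1\Gamma\ge0$ for all $t$. For
$t\in S\cup\{1\}$,
\begin{equation}\label{eq:kkt}
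\Gamma(t)=0,\qquad\alpha\EE[A_t^2]\le\frac1{\lambda(t)^2},\qquad
\alpha\EE[A_t]-\frac1{\lambda(t)}=\zeta.
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
2e=\alpha\EE[Y_1^2]=\int_0^1\frac{dt}{\lambda^2},\qquad
\alpha\int\EE[Y_t^2]\,\ell(dt)=\int_0^1\frac{dt}\lambda.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} \textit{First Step. Existence.}
By \eqref{eq:Vupper}, $\lambda(0)$ is bounded along a maximizing sequence.
By concavity and monotonicity, a subsequence converges locally uniformly on
$[0,1)$ to an element of $\cL$. The limit is a maximizer, by the continuity
of $V$ and Fatou's lemma.

Suppose that a maximizer has $\chi=0$. Since $\int dt/\lambda<\infty$, it
is not affine near $1$. Choose $t_0\in(0,1)$ with
$\alpha\lambda(t_0)^2<1$. Let $\tilde\lambda\in\cL$ equal $\lambda$ before
$t_0$, and equal its right tangent at $t_0$ afterwards. By
\eqref{eq:tangent},
\[
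\cP(\tilde\lambda)-\cP(\lambda)\ge\frac12\int_{t_0}^1(\tilde\lambda-\lambda)
\Bigl(\frac1{\lambda\tilde\lambda}-\alpha\Bigr)dt>0,
\]
a contradiction.

\textit{Second Step. First variation.}
Move from $\lambda$ towards any $\tilde\lambda\in\cL$ and use
\eqref{eq:tangent}. Maximality gives
$\int\Gamma\,d(\tilde\ell-\ell)\ge0$. As $\cL$ is a cone, this means
$\int\Gamma\,d\tilde\ell\ge0$ and $\int\Gamma\,d\ell=0$. With
$\Xi(t)=\int_t^1\Gamma$, we obtain
\[
\Gamma(1)\ge0,\qquad\Xi\ge0,\qquad\chi\Gamma(1)+\int\Xi\,dy=0.
\]
So $\Gamma(1)=0$ and $\Xi=0$ on $S$. Since $\Xi'(0)=-\alpha Y_0^2<0$, we
have $0\notin S$. The function $\Xi$ is $C^2$ on $(0,1]$, and
$\Xi=\Xi'=0$ on $S\cup\{1\}$. Hence $\Xi''\ge0$ there. This proves the
first two relations in \eqref{eq:kkt}. The equalities $\Gamma(1)=0$ and
$\int\Gamma\,d\ell=0$, together with \eqref{eq:dual}, give
\eqref{eq:energy}.

\textit{Third Step. A conserved quantity.}
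Let $\Theta(t)=\alpha\EE[A_t]-1/\lambda(t)$. Proposition
\ref{pr:fbsde}(iii) gives $\Theta'=y\Gamma'$. Since $\Gamma$ vanishes on
$S\cup\{1\}$, Fubini's theorem yields
\[
\Theta(t)=\Theta(1)+y(t)\Gamma(t),\qquad0<t<1.
\]
Thus $\Theta=\Theta(1)$ on $S$, and $\int_0^1\Theta=\Theta(1)$. On the
other hand,
\[
-\EE[Y_1^2]=\EE[Y_1G]=\sigma Y_0-\int_0^1\EE[A_t]\,dt
+\int\EE[Y_t^2]\,\ell(dt).
\]
Multiplying by $\alpha$ and using \eqref{eq:energy} gives
$\int_0^1\Theta=\zeta$. \qed

\subsection{End of the Proof of Theorem \ref{th:general}}

Proposition \ref{pr:zero} in the appendix gives $\limsup\EE[e_N]\le e$
and, with $g=0$, the matching lower bound in probability. Since $e_N\ge0$,
we get $e_N\to e$ in probability. The function $e(\alpha)$ is finite,
convex and non-decreasing, hence continuous. It vanishes for $\alpha<1$,
because $x$ can then be chosen orthogonal to all the $g_\mu$. It is
positive when $\alpha a_2>1$, as one sees by taking for $\lambda$ a large
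constant. This defines $\alpha_c$.

Let $\alpha>\alpha_c$, let $\lambda$ be a maximizer, and let $g$ be bounded
and Lipschitz. Apply Proposition \ref{pr:zero} to $\varepsilon g$ and
evaluate the perturbed energy at $x_N$:
\[
\frac\varepsilon N\sum_\mu g(h_\mu(x_N))\ge
\varepsilon\alpha\EE[g(G)]-C\varepsilon^2-o_{\PP}(1).
\]
Both signs of $\varepsilon$ are allowed, so the empirical law of the
$h_\mu(x_N)$ converges to the law of $G$. Since $G$ has no atom,
$z_N\to z$. The bound on $e_N$ gives uniform integrability of the negative
parts, so $p_N\to p$.

We have $A_1=\mathbf 1_{\{X_1<0\}}/(1+\chi)$. At $t=1$, \eqref{eq:kkt}
therefore reads
\[
z\le w^2,\qquad\zeta=\frac z{1+\chi}-\frac1\chi=(w-1)\Bigl(\frac zw-1\Bigr).
\]
This gives \eqref{eq:edge}. It also gives $z>w>1$, since $\zeta>0$.

It remains to deal with the dependence between $K_N$ and the $g_\mu$. Fix
a deterministic set $K$, and let $s_1,\dots,s_N$ be the square roots of the
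eigenvalues of $N^{-1}\sum_{\mu\in K}g_\mu g_\mu^\top$. If $g$ is
$1$-Lipschitz, the Hoffman--Wielandt inequality for singular values shows
that $N^{-1}\sum_ig(s_i)$ is a $1/N$-Lipschitz function of the Gaussian
entries. As in \cite{GZ}, it deviates from its mean by more than
$\varepsilon$ with probability at most $2e^{-N^2\varepsilon^2/2}$. This
survives a union bound over the $2^M$ sets $K$. The mean depends on $K$
only through $|K|$, so the Marchenko--Pastur theorem applies to $K_N$, with
ratio $z$. By interlacing, the restriction to $x_N^\perp$ does not change
the limit. Now \eqref{eq:hess} gives \eqref{eq:MP}. \qed

\section{\textbf{Marginal Stability near the Jamming Point}}
\label{se:marginal}

This section contains the main results. The first is a criterion for
marginal stability in terms of the number of contacts.

\begin{theorem}\label{th:marginal}
There is an absolute constant $\varepsilon_0>0$ with the following
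property. If $\sigma>0$, $\alpha>\alpha_c(\sigma)$ and
$\alpha^2(z-1)\le\varepsilon_0$, then $\theta_-=0$.
\end{theorem}

The second shows that the criterion is met near the threshold, and draws
the consequences. The symbol $\asymp$ denotes two-sided bounds with
positive constants depending only on $\sigma$.

\begin{theorem}\label{th:scaling}
For every $\sigma>0$ there is $\alpha_1>\alpha_c$ such that, for
$\alpha\in(\alpha_c,\alpha_1)$, the identity \eqref{eq:marginal} holds and
\[
p\asymp\alpha-\alpha_c,\qquad e\asymp(\alpha-\alpha_c)^2,\qquad
z-1=2\sqrt{\sigma p}+O(p).
\]
For these densities, the limiting density of vibrational frequencies is
\[
\mathcal D(\omega)=\frac{\omega^2\sqrt{4\sqrt z-\omega^2}}
{\pi(\omega^2+\omega_*^2)},\qquad0\le\omega\le2z^{1/4},
\]
where $\omega_*=\sqrt z-1\asymp\sqrt{\alpha-\alpha_c}$.
\end{theorem}

In particular, $\mathcal D(\omega)\sim2z^{1/4}\omega^2/(\pi\omega_*^2)$ as
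$\omega\to0$, and $\mathcal D$ is close to $2/\pi$ for
$\omega_*\ll\omega\ll1$.

We prove Theorem \ref{th:marginal} by contradiction. If there is a gap,
$S$ has a largest element $t_*<1$. We compare the relations \eqref{eq:kkt}
at $t_*$ and at $1$. The transition kernel between these times is made of
two Gaussian pieces, so we begin with an inequality for such laws.

\subsection{Two-Piece Gaussian Laws}

Let $\rho\in(0,1]$ and $s=\sqrt\rho$. For $h\in\RR$, let $\nu_h$ be the
probability measure with density proportional to
$\exp(hx-x_+^2/2-x_-^2/(2\rho))$. Define the following functions of $h$:
\[
q=\nu_h(x<0),\qquad I=\rho^{-1}\nu_h(x_-),\qquad J=\nu_h(x_+),\qquad
D=IJ,\qquad f=-I'.
\]
Put $r=\sqrt{\pi/8}<0.63$.

\begin{lemma}\label{le:two}
We have $J=h+I$, $I(0)=\sqrt{2/\pi}/(1+s)$, and
\begin{gather}
0<D\le f<1,\qquad f=q+(1-\rho)D,\label{eq:two1}\\
f(1-f)\le D\,\bigl[1-(1-\rho)f+rs\bigr].\label{eq:two2}
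\end{gather}
Moreover, $f(0)\ge c_0$ and $1-f(-1)\ge c_0$ for an absolute constant
$c_0>0$.
\end{lemma}

\noindent{\bf Proof.} \textit{First Step. The Mills ratio.}
Let $\Phi$ be the standard Gaussian distribution function, and set
\[
m=\Phi'/\Phi,\qquad k(h)=h+m(h),\qquad d=1/k-m.
\]
Then $m'=-mk$. The numbers $k$ and $k'=1-mk=dk$ are the mean and the
variance of $\mathcal N(h,1)$ conditioned to be positive. Hence $k,d>0$ and
\[
d'=1-d\,(k+1/k)\le1-2d.
\]
If $d$ exceeded $1/2$ somewhere, it would grow exponentially as
$h\to-\infty$. But $d\le1/k=O(|h|)$ there. Therefore $d\le1/2$. We also use
the classical fact that $m$ is convex \cite{Sam}.

\textit{Second Step. Identities.}
Let the subscript $1$ denote evaluation at $h$, and the subscript $2$
evaluation at $-sh$. The unnormalized masses of the positive and negative
half-lines are $1/m_1$ and $s/m_2$. With $Q=m_2+sm_1=k_2+sk_1$, we get
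\begin{equation}\label{eq:explicit}
q=\frac{sm_1}Q,\qquad1-q=\frac{m_2}Q,\qquad I=\frac{m_1k_2}Q,\qquad
J=\frac{m_2k_1}Q.
\end{equation}
This gives $J-I=h$ and the value of $I(0)$. Differentiation in $h$ amounts
to taking the covariance with $x$ under $\nu_h$. Thus
\[
f=\rho^{-1}{\rm Var}(x_-)+D\ge D,\qquad 1-f=J'={\rm Cov}(x_+,x)>0.
\]
Integration by parts gives $\nu_h(x_+^2)=hJ+1-q$, and we have
$\nu_h(x)=h+(1-\rho)I$. Hence $1-f=1-q-(1-\rho)D$, which completes the
proof of \eqref{eq:two1}.

We have $f(0)\ge I(0)^2\ge1/(2\pi)$. The formula for $J$ in
\eqref{eq:explicit} extends smoothly to $s=0$, where $J=k$. So $J'(-1)$ is
continuous and positive for $s\in[0,1]$. This provides $c_0$.

\textit{Third Step. The inequality.}
From $f=q+(1-\rho)D$ we compute
\[
\frac{f(1-f)}D=1-(1-\rho)f+R,\qquad R=\frac{q(1-q)}D-q-\rho(1-q).
\]
By \eqref{eq:explicit} and $Q=k_2+sk_1$,
\[
R=\frac s{k_1k_2}-\frac{s(m_1+sm_2)}Q=\frac{s(d_1+sd_2)}Q.
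\]
The convexity of $m$ gives $Q=m(-sh)+sm(h)\ge(1+s)m(0)$. Since $d\le1/2$,
we conclude that $R\le s/(2m(0))=rs$. \qed

\subsection{Proof of Theorem \ref{th:marginal}}

Take $\varepsilon_0\le1/100$, so that $z-1\le1/100$. Fix a maximizer
$\lambda$ and suppose that $\theta_->0$. By \eqref{eq:edge}, $z<w^2$, that
is, $\Gamma'(1)<0$.

\vskip 2pt
\textit{First Step. The last interval.}
The set $S$ is not empty. Otherwise $\lambda$ would be constant and
$X_1=\sigma+W_1$. Then $z=\alpha a_0$, and $\Gamma(1)=0$ would give
$w^2=\alpha a_2$. But Gaussian integration by parts gives
$a_2=a_0-\sigma a_1<a_0$, which contradicts $z\le w^2$.

Since $\Gamma$ vanishes on $S\cup\{1\}$ and $\Gamma'(1)<0$, the set $S$
does not accumulate at $1$. It has a largest element $t_*\in(0,1)$, and $y$
is a positive constant on $[t_*,1)$. Set
\[
\rho=\frac{\Lambda(1)}{\Lambda(t_*)}\in(0,1),\qquad
w_*=1+\frac1{\lambda(t_*)},\qquad U=\frac{X_{t_*}}{\sqrt{1-t_*}}.
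\]
We have $1+y(1-t_*)/\Lambda(1)=1/\rho$. By Proposition \ref{pr:fbsde}(iv),
the law of $X_1/\sqrt{1-t_*}$ given $U=h$ is $\nu_h$, and
\[
\Lambda(t_*)\,v\bigl(t_*,h\sqrt{1-t_*}\bigr)=\sqrt{1-t_*}\;I(h).
\]
Consequently $z=\alpha\EE[q(U)]$ and $\Lambda(t_*)A_{t_*}=f(U)$. By the
convexity of $v$, the function $f$ is non-increasing. Introduce
\[
\Delta=\alpha\EE[D(U)],\qquad\bar f=\frac{\EE[D(U)f(U)]}{\EE[D(U)]}.
\]

\textit{Second Step. What optimality requires.}
By \eqref{eq:two1}, $\alpha\EE[f(U)]=z+(1-\rho)\Delta$. The last relation
in \eqref{eq:kkt}, at $t_*$ and at $1$, gives
\[
\frac{z+(1-\rho)\Delta}{\Lambda(t_*)}-\frac1{\lambda(t_*)}
=\frac z{\Lambda(1)}-\frac1\chi.
\]
Since $\lambda(t_*)-\chi=(1-\rho)\Lambda(t_*)$, this simplifies to
\begin{equation}\label{eq:ww}
z-\rho\Delta=ww_*,\qquad\text{and in particular}\qquad\rho\Delta\le z-1.
\end{equation}
The inequality in \eqref{eq:kkt}, at the same two times, gives $z\le w^2$
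and $\alpha\EE[f(U)^2]\le w_*^2$. Multiplying them, we obtain
\[
\alpha\EE[f(U)^2]\le\frac{(z-\rho\Delta)^2}z
\le z-2\rho\Delta+\rho\Delta(z-1).
\]
In the opposite direction, \eqref{eq:two1} and \eqref{eq:two2} give
\[
f^2=f-f(1-f)\ge q-2\rho D+D\,[\rho+(1-\rho)f-rs].
\]
Evaluate at $U$, take expectations and compare. We find
\begin{equation}\label{eq:key}
\rho+(1-\rho)\bar f-rs\le\rho(z-1)\le\rho/100.
\end{equation}
The remaining steps show that $\bar f$ is too large for this to hold.

\vskip 2pt
\textit{Third Step. The law of $U$ has little mass in $[-1,0]$.}
As $\bar f\le\rho+(1-\rho)\bar f$, \eqref{eq:key} gives $\bar f\le s$. Also
$\bar f\ge\Delta/\alpha$, by $f\ge D$ and the Cauchy--Schwarz inequality.
With \eqref{eq:ww}, this yields
\[
\Delta^3\le\alpha^2\rho\Delta\le\alpha^2(z-1)\le\varepsilon_0.
\]
Let $\Psi$ be the distribution function of $U$. By \eqref{eq:two2},
$f(1-f)\le2D$. Since $f$ is non-increasing, we deduce that $f\le2D/c_0$ on
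$[-1,\infty)$ and $D\ge c_0^2/2$ on $[-1,0]$. Therefore
\[
1\le\alpha\EE[f(U)]\le\alpha\Psi(-1)+\frac{2\Delta}{c_0},\qquad
\alpha\bigl(\Psi(0)-\Psi(-1)\bigr)\le\frac{2\Delta}{c_0^2}.
\]
If $\varepsilon_0$ is small enough, in terms of $c_0$ only, then
$\Psi(-1)>0$ and
\[
\kappa:=\log\frac{\Psi(0)}{\Psi(-1)}\le\frac1{15}\le\frac{I_0}5,\qquad
\text{where }I_0=I(0).
\]

\textit{Fourth Step. Lower bound on $\bar f$.}
By Proposition \ref{pr:fbsde}(ii), $\Psi$ is log-concave. On $[0,\infty)$,
the function $(\log\Psi)'$ is thus non-increasing, with values in
$[0,\kappa]$. It follows that $U$ has a density $\Psi'=\Psi(\log\Psi)'$
there, and that $e^{-\kappa h}\Psi'(h)$ is non-increasing. Apply
Chebyshev's integral inequality to this function and to $f$, with the
measure $D(h)e^{\kappa h}dh$:
\begin{equation}\label{eq:cheb}
\frac{\EE[D(U)f(U);U\ge0]}{\EE[D(U);U\ge0]}
\ge\frac{\int_0^\infty Dfe^{\kappa h}\,dh}{\int_0^\infty De^{\kappa h}\,dh}.
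\end{equation}
On $[0,\infty)$ we have $J\ge I_0$, so $-I'=f\ge D\ge I_0I$ and
$I\le I_0e^{-I_0h}$. Hence
\[
\int_0^\infty Dfe^{\kappa h}\,dh\ge-I_0\int_0^\infty II'\,dh=\frac{I_0^3}2,
\]
while
\[
\int_0^\infty De^{\kappa h}\,dh\le-\int_0^\infty I'e^{\kappa h}\,dh
=I_0+\kappa\int_0^\infty Ie^{\kappa h}\,dh\le\frac{I_0^2}{I_0-\kappa}.
\]
The ratio in \eqref{eq:cheb} is at least $I_0(I_0-\kappa)/2\ge2I_0^2/5$. On
$(-\infty,0]$ we have $f\ge f(0)\ge I_0^2$. Altogether,
\[
\bar f\ge\frac25I_0^2=\frac4{5\pi(1+s)^2}\ge\frac1{4(1+s)^2}.
\]

\textit{Fifth Step. Conclusion.}
The convex function $(1-s)/(1+s)$ lies above its tangent $(7-8s)/9$ at
$s=1/2$. The left-hand side of \eqref{eq:key} is therefore at least
\[
s^2+\frac{1-s}{4(1+s)}-0.63\,s\ge s^2-0.853\,s+\frac7{36}
\ge\frac7{36}-\frac{0.853^2}4>0.012.
\]
This contradicts \eqref{eq:key}. \qed

\subsection{Proof of the Scaling Laws}

We now prove Theorem \ref{th:scaling}. Throughout,
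$\alpha_c<\alpha\le\alpha_c+1$, and $\lambda$ is a maximizer.

\vskip 2pt
\textit{First Step. $z\to1$ as $\alpha\downarrow\alpha_c$.}
Fix $\eta>0$ and a set $K$ of $n=\lceil(1+\eta)N\rceil$ indices. The
minimum of $\sum_{\mu\in K}h_\mu(x)^2$ over all $x\in\RR^N$ is the squared
distance from $(\sigma,\dots,\sigma)$ to a uniformly distributed
$N$-dimensional subspace of $\RR^n$. It has the law of
$\sigma^2n\,T/(T+T')$, where $T$ and $T'$ are independent chi-square
variables with $n-N$ and $N$ degrees of freedom. For $\delta\le1/4$,
\[
\PP\Bigl\{\frac T{T+T'}\le\delta\Bigr\}\le\PP\{T\le2\delta T'\}
\le\EE\bigl[e^{T'/4-T/(8\delta)}\bigr]\le2^{N/2}(4\delta)^{\eta N/2}.
\]
For $\delta=\delta(\eta,\sigma)$ small, this is $o(2^{-M})$. By a union
bound over $K$, the inequality $z>1+\eta$ forces $2e\ge\sigma^2\delta$.
Since $e\to0$ as $\alpha\downarrow\alpha_c$, we get $z\to1$.

Theorem \ref{th:marginal} now gives \eqref{eq:marginal} on some interval
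$(\alpha_c,\alpha_1)$. There $\theta_-=0$, $\theta_+=4\sqrt z$ and
$\zeta=\omega_*^2$. The formula for $\mathcal D$ follows from
\eqref{eq:MP} with $\theta=\omega^2$.

\vskip 2pt
\textit{Second Step. $p\asymp\sqrt e$.}
The Cauchy--Schwarz inequality gives $p^2\le2\alpha e$. For the converse,
let $R=4p=4\alpha Y_0\ge Y_0$. By It\^o's formula, the bound
$A\le1/\lambda$, Markov's inequality and \eqref{eq:energy},
\[
\EE[(Y_1-R)_+^2]=\int_0^1\EE[A_t^2;Y_t>R]\,dt
\le\frac{Y_0}R\int_0^1\frac{dt}{\lambda^2}=\frac14\EE[Y_1^2].
\]
Thus $\|Y_1\|_2\le R+\|Y_1\|_2/2$, and $\sqrt{2e/\alpha}\le8p$. In
particular $\zeta=\sigma p+O(p^2)$, and \eqref{eq:marginal} gives
\[
z-1=2\sqrt\zeta+\zeta=2\sqrt{\sigma p}+O(p).
\]

\textit{Third Step. $\sqrt e\asymp\alpha-\alpha_c$.}
Let $B=\int_0^1dt/\lambda$. By \eqref{eq:energy}, $B\le\sqrt{2e}$ and
$B\ge\alpha\lambda(0)Y_0^2$. Also $B\ge1/\lambda(0)$. Multiplying the two
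lower bounds gives $B^2\ge p^2/\alpha$, so $B\asymp\sqrt e$. Wherever the
convex function $e$ is differentiable, $e'(\alpha)=V(\lambda)$, so that
\[
\alpha e'(\alpha)=e+B/2\asymp\sqrt e.
\]
Hence $(\sqrt e\,)'\asymp1$ almost everywhere. Integrating from $\alpha_c$
completes the proof. \qed

\section{\textbf{A Spectral Gap Far from Jamming}}
\label{se:gap}

We now show that marginal stability fails in part of the jammed phase. When
$\sigma$ is large, a gapless spectrum would cost more energy than a simple
affine trial function allows.

\begin{theorem}\label{th:gap}
There is $\sigma_0$ such that, for every $\sigma\ge\sigma_0$, we have
$\theta_->0$ for all sufficiently large $\alpha$.
\end{theorem}

\noindent{\bf Proof.} We use the standard estimates
$a_0\le e^{-\sigma^2/2}$ and $a_j\sim j!\,a_0\sigma^{-j}$ as
$\sigma\to\infty$. Fix a large $\sigma$ and let $\alpha\to\infty$. Let
$\lambda$ be a maximizer, and put
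\[
B=\int_0^1\frac{dt}\lambda,\qquad\gamma=\sqrt{\alpha a_0},\qquad b=1/\sigma.
\]

\textit{First Step. The limit $\alpha\to\infty$.}
Small constant trial functions give
$V(\lambda)\ge e/\alpha\ge a_2/2-o(1)$. The middle expression in
\eqref{eq:Vupper} is strictly decreasing in $\lambda(0)$, with limit
$a_2/2$ at $0$. Hence $\lambda(0)\to0$. It follows that
$X_1\to\sigma+W_1$ in $L^1$, so $z/\alpha\to a_0$. By \eqref{eq:stab},
$Y_1\to\xi:=(\sigma+W_1)_-$ in $L^2$. Gaussian hypercontractivity and
H\"older's inequality give
\[
\EE[\xi_t^2]\le\|\xi\|_{1+t}^2\le a_2\,a_0^{(1-t)/(1+t)}.
\]
At $t=1-b$ this is at most $a_2e^{-\sigma/4}$. For large $\alpha$ we thus
have
\begin{equation}\label{eq:late}
\EE[Y_1^2]-\EE[Y_{1-b}^2]\ge a_2/2.
\end{equation}

\textit{Second Step. Upper bound on $B$.}
Since $V\le a_2/2$, we have $B\le\alpha a_2-2e$. Take
$\tilde\lambda(t)=\tilde\chi+\tilde y(1-t)$. From \eqref{eq:affine} and
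$e^{-x}\le1-x+x^2/2$ for $x\ge0$, we get
$V(\tilde\lambda)\ge a_2(1-\tilde\chi)/2-\tilde ya_4/8$. Then
$e\ge\cP(\tilde\lambda)$ gives
\[
B\le\alpha a_2\tilde\chi+\frac{\alpha a_4\tilde y}4
+\frac1{\tilde y}\log\Bigl(1+\frac{\tilde y}{\tilde\chi}\Bigr).
\]
Choose $\tilde\chi=1/\gamma$ and
$\tilde y=\sigma^2\sqrt{\log\sigma}/\gamma$. With an absolute constant $C$,
\begin{equation}\label{eq:Bup}
B\le C\gamma\sigma^{-2}\sqrt{\log\sigma}.
\end{equation}

\textit{Third Step. Lower bound on $B$.}
As $\Gamma(1)=0$, we can write
$\Gamma(t)=\int_t^1\lambda^{-2}-\alpha(\EE[Y_1^2]-\EE[Y_t^2])$. The
inequality $\int_{1-2b}^1\Gamma\ge0$ and \eqref{eq:late} give
\[
\frac{\alpha a_2}4\le\int_{1-2b}^1\frac{dt}{\lambda^2}
\le\frac{2b}{\chi\,\lambda(1-2b)},
\]
where the second inequality holds because $\lambda$ lies above its chord.
Concavity also gives $\lambda(t)\le(1-t)\lambda(1-2b)/(2b)$ for
$t\le1-2b$. Hence
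\[
B\ge\frac{2b}{\lambda(1-2b)}\log\frac1{2b}
\ge\frac{\chi\alpha a_2}4\log\frac\sigma2.
\]
If $\theta_-=0$, then $\chi=1/(\sqrt z-1)\ge1/(2\gamma)$ for large
$\alpha$. This gives $B\ge\gamma\sigma^{-2}\log(\sigma/2)/8$, which
contradicts \eqref{eq:Bup} when $\sigma$ exceeds an absolute constant. \qed

\section{\textbf{Appendix}}

\subsection{From Positive to Zero Temperature}

For continuous $\psi$, put $H_N^\psi(x)=N^{-1}\sum_\mu\psi(h_\mu(x))$ and
\[
F_{N,\beta}(\psi)=-\frac1{\beta N}\log\int e^{-\beta NH_N^\psi(x)}\,dx,
\]
where $dx$ is the uniform probability measure on the sphere. Let
$\cL_\beta$ be the set of $\lambda\in\cL$ with $\chi=0$ and $y\le\beta$.
The main theorem of \cite{OA1} states that, for $\alpha,\beta>0$ and
bounded continuous $\psi$,
\begin{equation}\label{eq:OA}
F_{N,\beta}(\psi)\longrightarrow\sup_{\lambda\in\cL_\beta}
\Bigl\{\alpha V_\psi(\lambda)
-\frac12\int_0^1\Bigl(\frac1{\lambda(t)}-\frac1{\beta(1-t)}\Bigr)dt\Bigr\}
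\end{equation}
in expectation and in probability. In the notation of that paper, the
potential is $-\psi(\sigma+\cdot)$, the order parameter is $y/\beta$, and
the control is $\beta u$.

\begin{proposition}\label{pr:zero}
We have $\limsup_N\EE[e_N]\le e$. Moreover, let $\lambda\in\cL$ satisfy
$\cP(\lambda)>-\infty$, let $G=X_1+\chi Y_1$, and let $g$ be bounded and
Lipschitz. Then
\[
\min_{|x|=1}H_N^{\phi+g}(x)\ge\cP(\lambda)+\alpha\EE[g(G)]
-\frac\alpha2\lambda(0)\Lip(g)^2-o_\PP(1).
\]
\end{proposition}

\noindent{\bf Proof.} \textit{First Step. Upper bound.}
Let $\psi=\phi\wedge R$, and let $\langle\cdot\rangle$ be the associated
Gibbs average. On the set where $\phi(h_1)>R$, the factor
$e^{-\beta\psi(h_1)}$ takes its smallest value. Removing the first
constraint from the Gibbs measure therefore cannot decrease
$\langle(\phi(h_1)-R)_+\rangle$, and it makes the measure independent of
$g_1$. Also $\langle H_N^\psi\rangle\le F_{N,\beta}(\psi)$, since relative
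entropy is non-negative. Thus
\[
\EE[e_N]\le\EE\langle H_N\rangle\le\EE[F_{N,\beta}(\psi)]
+\alpha\EE[(\phi(\sigma+W_1)-R)_+].
\]
Let $\lambda\in\cL_\beta$ and $\tilde\lambda=\lambda+1/\beta$. As
$\Lip(\psi)^2=2R$, the additional atom of $\tilde\ell$ lowers the cost by
at most $R/\beta$. So $V_\psi(\lambda)\le V(\tilde\lambda)+R/\beta$. Since
$\lambda\le\beta(1-t)$,
\[
\frac1\lambda-\frac1{\beta(1-t)}\ge
\frac1{\tilde\lambda}-\frac1{\beta(1-t)+1/\beta}.
\]
The limit in \eqref{eq:OA} is therefore at most
$e+\alpha R/\beta+\log(1+\beta^2)/(2\beta)$. Let $N$, then $\beta$, then
$R$ tend to infinity.

\vskip 2pt
\textit{Second Step. Lower bound for Lipschitz potentials.}
Let $\psi$ be Lipschitz and bounded below. We claim that
\begin{equation}\label{eq:lower}
\min H_N^\psi\ge\alpha V_\psi(\lambda)-\frac12\int_0^1\frac{dt}\lambda
-o_\PP(1).
\end{equation}
Clipping a control at $\pm\Lip(\psi)$ does not increase its cost, for
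$\psi$ or for $\psi\wedge R$. Hence
$V_{\psi\wedge R}(\lambda)\to V_\psi(\lambda)$ as $R\to\infty$, and we may
assume that $\psi$ is bounded.

With probability tending to one, the matrix with rows $g_\mu$ has norm
$O(\sqrt N)$, so $H_N^\psi$ is $C$-Lipschitz with $C=C(\alpha,\psi)$. A cap
of radius $\delta\le1$ has measure at least $(\delta/3)^N$. On that event,
\[
F_{N,\beta}(\psi)\le\min H_N^\psi+C\delta+\beta^{-1}\log(3/\delta).
\]
For $\beta\ge\lambda(0)$, test \eqref{eq:OA} with
$\lambda_\beta=\min(\lambda,\beta(1-t))\in\cL_\beta$. The integrand in
\eqref{eq:OA} is then at most $1/\lambda$. The measures $\ell_\beta$ and
$\ell$ have the same mass, and $\ell$ is obtained by moving the mass of
$\ell_\beta$ to later times. A control for $\ell_\beta$ can be postponed
accordingly, and averaged where mass merges. This preserves adaptedness and
$G^u$, and by Jensen's inequality it does not increase the cost. So
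$V_\psi(\lambda_\beta)\ge V_\psi(\lambda)$. Taking $\delta$ small and then
$\beta$ large proves \eqref{eq:lower}.

\vskip 2pt
\textit{Third Step. The quadratic penalty.}
The function $\phi_T(h)=\max_{0\le a\le T}(-ah-a^2/2)$ is Lipschitz, and
$0\le\phi_T\le\phi$. Take $\xi=Y_1\wedge T$, and let $G^\xi$ correspond to
the control $(\xi_t)$. For every control $u$,
\[
g(G^u)\ge g(G^\xi)-\Lip(g)\int|u_t-\xi_t|\,\ell(dt).
\]
Together with \eqref{eq:square}, this gives
\[
V_{\phi_T+g}(\lambda)\ge\cJ_\lambda(\xi)+\EE[g(G^\xi)]
-\tfrac12\lambda(0)\Lip(g)^2.
\]
Apply \eqref{eq:lower} to $\phi_T+g$ and let $T\to\infty$. Then
$\xi\to Y_1$ in $L^2$, so $\cJ_\lambda(\xi)\to V(\lambda)$ and
$G^\xi\to G$ in $L^2$. \qed

\end{document}
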